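\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\Exp}{\mathrm{Exp}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{nota}[defn]{Notation}
\theoremstyle{plain}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{Thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title[Minimality of algebraic geodesic flows]{Minimality and triviality of algebraic geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unitary geodesic equation of a compact real algebraic Riemannian manifold with negative curvature has a minimal and trivial generic type, in every dimension. This confirms an expectation of Jaoui, who proved orthogonality to the constants and later treated the case of surfaces.

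Negative curvature is not needed. A non-flat manifold with non-positive curvature satisfies the conclusion if and only if it has rank one. The conclusion also holds for every algebraic metric on a surface of negative Euler characteristic, and for very general metrics of large degree on any compact manifold of dimension at least two.
\end{abstract}

\maketitle

1. Let $(X,g)$ be a smooth pseudo-Riemannian variety over $\R$, that is, a smooth variety with a non-degenerate algebraic symmetric $2$-form. Assume that $X$ is absolutely irreducible of dimension $n\geq 2$. The geodesics are described by an algebraic vector field $v$ on the tangent bundle $TX$, tangent to the fibres of the energy $H_g(x,u)=\frac12 g_x(u,u)$. The fibre $SX=H_g^{-1}(\frac12)$, endowed with $v$, is the \textit{unitary geodesic $D$-variety} of $(X,g)$.

The main theorem of Jaoui's article \cite{J2} states that if $X(\R)$ is a compact Riemannian manifold with negative curvature, then the generic type of $(SX,v)$, in the theory of differentially closed fields, is \textit{orthogonal to the constants}. In the introduction of that article, he expects this type to be \textit{minimal and trivial}, at least when $n=2$.

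These two properties are much stronger. Minimality says that a generic solution has transcendence degree $0$ or $2n-1$ over every differential field containing $\C$, so that the order of the equation can never be lowered. Triviality says that generic solutions are algebraically independent as soon as they are pairwise independent. \\

2. The closest earlier work is \cite{J3}. Jaoui proves there that an algebraically presented compact mixing Anosov flow \textit{of dimension three} has no non-trivial rational factor and is generically disintegrated. We therefore regard the case of negatively curved surfaces as his. The proof analyses the invariant distributions of the flow, and uses that the stable and unstable bundles are line bundles. To our knowledge, the question has remained open for every $n\geq 3$.

Two minimality criteria valid in all dimensions are given in \cite{J4}, building on \cite{JM}. Neither applies to $(SX,v)$. One requires a non-resonant zero of the vector field, and $v$ has no zero. The other requires the projectivised cotangent bundle to have only one proper invariant horizontal subvariety, and the contact form of $SX$ provides a second one. \\

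3. By a \textit{Riemannian component} of $(X,g)$, we mean a compact connected component of $X(\R)$ on which $g$ is positive definite. Nothing is assumed about the other components.

\begin{thmx}\label{A}
Let $(X,g)$ be an absolutely irreducible smooth pseudo-Riemannian variety over $\R$ of dimension $n\geq2$, with a Riemannian component $M$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $M$ has negative curvature or, more generally, its geodesic flow is Anosov;
\item[(b)] $M$ has non-positive curvature and rank one;
\item[(c)] $n=2$ and the geodesic flow of $M$ has positive topological entropy, which is automatic if $\chi(M)<0$.
\end{itemize}
Then, for every $c\in\C\setminus\{0\}$, the $D$-variety $(H_g^{-1}(c),v)$ is absolutely irreducible and its generic type is minimal and trivial.
\end{thmx}

Here \textit{rank one} means that some geodesic has no non-zero parallel normal Jacobi field. In non-positive curvature, this is the exact condition.

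\begin{thmx}\label{B}
Let $(X,g)$ be an absolutely irreducible smooth pseudo-Riemannian variety over $\R$, with a Riemannian component $M$ which has non-positive curvature and is not flat. The following are equivalent:
\begin{itemize}
\item[(i)] $M$ has rank one;
\item[(ii)] the generic type of $(SX,v)$ is minimal and trivial;
\item[(iii)] the generic type of $(SX,v)$ is orthogonal to the constants;
\item[(iv)] $(SX,v)$ has no non-constant rational integral.
\end{itemize}
\end{thmx}

For very general metrics, neither curvature nor topology plays any role. Let $V_d$ be the space of symmetric $2$-forms $\sum g_{ij}\,dx_i\,dx_j$ on $\A^N$, where the $g_{ij}$ are polynomials of degree at most $d$. An element of $V_d(\C)$ is \textit{generic over} a field $k\subset\C$ if its coordinates in the monomial basis are algebraically independent over $k$. When we restrict a symmetric form to a subvariety, we always discard the locus where it degenerates.

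\begin{thmx}\label{C}
Let $X\subset\A^N_\R$ be a smooth absolutely irreducible locally closed subvariety of dimension $\geq2$, defined over a countable field $k\subset\R$. Assume that $X(\R)$ has a compact connected component. For $d$ large enough and every $g\in V_d(\C)$ generic over $k$, the unitary geodesic $D$-variety of $(X,g)$ has a minimal and trivial generic type.
\end{thmx}

It follows that \textit{every} compact connected Riemannian manifold of dimension $\geq 2$ is a $\mathcal C^\infty$-limit of algebraic ones with this property (Corollary \ref{approx}). The property also holds for a very general surface of degree $\geq4$ in Euclidean $3$-space (Corollary \ref{quartic}). \\

4. These theorems rest on a criterion for algebraic Reeb vector fields, which involves no mixing or transitivity assumption.

\begin{thmx}\label{D}
Let $Y$ be a smooth absolutely irreducible variety over $\R$ of dimension $\geq3$, and let $v$ be the Reeb vector field of an algebraic contact form on $Y$. Assume that the hyperbolic periodic orbits lying in some compact connected component of $Y(\R)$ are Zariski-dense in $Y$. Then the generic type of $(Y,v)$ is minimal and trivial.
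\end{thmx}

As in \cite{J3} and \cite{JM}, the main task is to exclude rational factors $f:(Y,v)\dashrightarrow(Z,w)$. We do this without classifying invariant distributions. The periodic orbits force the contact form to vanish on the fibres of $f$. It therefore immerses each fibre into a cotangent space of $Z$, as in the classical theory of Legendre fibrations. Over a periodic point, the return map of the fibre becomes the restriction of a hyperbolic affine map. But this return map also preserves a finite smooth measure, which contradicts Poincar\'e recurrence.

All our results concern generic solutions. We do not claim strong minimality, and we do not determine which pairs of generic solutions are dependent. \\

5. The first section collects the results that we quote from model theory and introduces Reeb $D$-varieties. The second section proves Theorem \ref{D}. The third section produces Zariski-dense families of hyperbolic closed geodesics. The last section contains the proofs of Theorems \ref{A}, \ref{B} and \ref{C} and of their corollaries.

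\tableofcontents

\section{Minimal types and Reeb $D$-varieties}

We fix a sufficiently saturated differentially closed field $(\mathcal U,\delta)$ containing $(\C,0)$. A \textit{$D$-variety} $(Y,v)$ is a smooth variety over a subfield of $\C$ with a regular vector field. If $Y$ is absolutely irreducible, its generic type is stationary, and we always view it as a type $p$ over $\C$. For a realisation $a$ of $p$, the differential field $\C(a)$ is isomorphic to $\C(Y)$ with the derivation defined by $v$. Its constants are the \textit{rational integrals} of $(Y,v)$.

\subsection{Minimal types}

A stationary type is \textit{minimal} if it is not algebraic and all its forking extensions are algebraic. A minimal type is \textit{trivial} if pairwise independent realisations are always independent. A minimal trivial type is orthogonal to the constants. We use three known results.

\begin{Thm}[Jaoui, \cite{J1}]\label{jaoui}
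The generic type of an absolutely irreducible $D$-variety $(Y,v)$ is orthogonal to the constants if and only if no power $(Y,v)^N$ has a non-constant rational integral.
\end{Thm}

\begin{Thm}[Moosa--Pillay, {\cite[Proposition 2.3]{MP}}]\label{mp}
Let $\mathrm{tp}(b/A)$ be a non-algebraic stationary type of finite rank. Assume that $b\in\mathrm{acl}(Ac)$ for every $c\in\mathrm{dcl}(Ab)\setminus\mathrm{acl}(A)$. Then either this type is almost internal to a non locally modular minimal type, or $b$ is interalgebraic over $A$ with a finite tuple of independent realisations of a locally modular minimal type over $A$.
\end{Thm}

\begin{Thm}[Hrushovski--Sokolovi\'c; see \cite{HI} and {\cite[Section 5.1]{CFN}}]\label{hs}
A minimal type which is orthogonal to the constants is locally modular. If moreover it is a type over a field of constants, then it is trivial.
\end{Thm}

\begin{cor}\label{minimaltuple}
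Let $a$ realise the generic type of an absolutely irreducible $D$-variety of positive dimension. If this type is orthogonal to the constants, then some finite tuple from $\C(a)^{alg}$ has a minimal type over $\C$.
\end{cor}

\begin{proof}
Choose $b\in\C(a)\setminus\C$ such that the differential field $\C\langle b\rangle$ has the least possible transcendence degree. Then $\mathrm{tp}(b/\C)$ satisfies the hypothesis of Theorem \ref{mp}. It is orthogonal to the constants, so Theorem \ref{hs} excludes the first alternative.
\end{proof}

\subsection{Reeb $D$-varieties}

\begin{defn}
Let $Y$ be a smooth variety of dimension $2m+1\geq3$. A \textit{contact form} is a regular $1$-form $\alpha$ such that $\Omega=\alpha\wedge(d\alpha)^m$ vanishes nowhere. Its \textit{Reeb vector field} $v$ is defined by $\alpha(v)=1$ and $i_vd\alpha=0$. We then call $(Y,v)$ a \textit{Reeb $D$-variety} and we set $\xi=\ker\alpha$.
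\end{defn}

\begin{nota}\label{notation}
Suppose that $Y$ and $\alpha$ are defined over $\R$, and let $\Sigma$ be a compact connected component of $Y(\R)$. The flow $(\phi_t)_{t\in\R}$ of $v$ on $\Sigma$ is analytic and preserves $\alpha$, $\xi$ and $\Omega$. A periodic point $q$, of period $T>0$, is \textit{hyperbolic} if $d\phi_T$ has no eigenvalue of modulus one on $\xi_q$. In that case
$$T_q\Sigma=\R v(q)\oplus\xi_q,\qquad \xi_q=E^s_q\oplus E^u_q,$$
where $E^s_q$ and $E^u_q$ are the contracted and expanded subspaces. We write $\Hyp(\Sigma)$ for the set of hyperbolic periodic points.
\end{nota}

\begin{lem}\label{reeb}
Let $(X,g)$ be an absolutely irreducible smooth pseudo-Riemannian variety of dimension $n\geq2$ over a subfield of $\C$.
\begin{itemize}
\item[(i)] $(SX,v)$ is an absolutely irreducible Reeb $D$-variety.
\item[(ii)] For $c\in\C\setminus\{0\}$, the $D$-variety $(H_g^{-1}(c),v)$ is absolutely irreducible. Its generic type is minimal and trivial if that of $(SX,v)$ is.
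\end{itemize}
\end{lem}

\begin{proof}
(i) The projection $SX\to X$ is smooth and surjective. Its geometric fibres are isomorphic to the irreducible quadric $u_1^2+\dots+u_n^2=1$. Hence $SX$ is absolutely irreducible.

Let $\theta$ be the canonical $1$-form of $T^*X$, transported to $TX$ by $g$. The fibrewise Euler field $E$ satisfies $i_Ed\theta=\theta$, and it is transverse to $SX$ because $E(H_g)=2H_g$. So $\theta\wedge(d\theta)^{n-1}=\frac1n i_E(d\theta)^n$ restricts to a volume form on $SX$. Finally $\theta(v)=2H_g$ and $i_vd\theta=-dH_g$, so $v$ is the Reeb field of $\theta_{|SX}$.

(ii) Choose $b\in\C$ with $b^2=2c$. The map $(x,u)\mapsto(x,bu)$ is an isomorphism from $(SX,bv)$ to $(H_g^{-1}(c),v)$, as observed in \cite[Section 1.3]{J2}. The solutions of $(SX,bv)$ in $(\mathcal U,\delta)$ are the solutions of $(SX,v)$ in $(\mathcal U,b^{-1}\delta)$. The latter is again a saturated differentially closed field, with the same $\C$-definable sets as $(\mathcal U,\delta)$.
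\end{proof}

An orbit may leave the domain of a rational map and come back. The following lemma deals with this difficulty.

\begin{lem}\label{continuation}
Let $V$ be a complex variety, $V^\circ\subset V$ a Zariski-open subset and $R\subset V^\circ$ a Zariski-closed subset. Let $\gamma:\R\to V(\C)$ be a real-analytic curve with $\gamma(t)\in R$ for $t$ near $0$. Then $\gamma(t)\in R$ whenever $\gamma(t)\in V^\circ$.
\end{lem}

\begin{proof}
Let $\overline R$ be the closure of $R$ in $V$. The set $\gamma^{-1}(\overline R)$ is a closed analytic subset of $\R$ with non-empty interior, so it equals $\R$. Moreover $\overline R\cap V^\circ=R$.
\end{proof}

\section{A dynamical criterion of minimality}

In this section, $(Y,v)$ is an absolutely irreducible Reeb $D$-variety over $\R$, with contact form $\alpha$. We fix a compact connected component $\Sigma$ of $Y(\R)$ and assume that \textit{$\Hyp(\Sigma)$ is Zariski-dense in $Y$}. We set $K=\C(Y)$. The derivation defined by $v$ on $K$, and its extension to $K^{alg}$, are denoted by $\delta$.

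\subsection{Rational integrals}

\begin{Prop}\label{integrals}
No power $(Y,v)^N$ has a non-constant rational integral. In particular, the field of constants of $K^{alg}$ is $\C$, and the generic type of $(Y,v)$ is orthogonal to the constants.
\end{Prop}

\begin{proof}
Let $h$ be a rational integral, and let $(\Phi_t)$ be the product flow on $\Sigma^N$. Take a point $Q=(q_1,\dots,q_N)\in\Hyp(\Sigma)^N$ at which $h$ is regular, and a tangent vector $u$ at $Q$. The identity
$$dh(d\Phi_t(u))=dh(u)$$
holds for small $t$. By Lemma \ref{continuation}, it holds whenever $h$ is regular at $\Phi_t(Q)$.

The orbit of $Q$ is an orbit of a translation flow on a torus, so $\Phi_{t_j}(Q)\to Q$ for some sequence $t_j\to+\infty$. If $u\in\bigoplus E^s_{q_i}$, then $d\Phi_{t_j}(u)\to0$, and therefore $dh(u)=0$. Reversing time, we see that $dh$ also vanishes on $\bigoplus E^u_{q_i}$.

The points $Q$ are Zariski-dense, so $dh$ vanishes identically on $\xi\oplus\dots\oplus\xi$. Since $d\alpha$ is non-degenerate on $\xi$, the sections of $\xi$ and their brackets span $TY$. Hence $h$ is constant. The constants of $K^{alg}$ are algebraic over those of $K$, and the last assertion follows from Theorem \ref{jaoui}.
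\end{proof}

\subsection{Algebraic symmetries}

\begin{Prop}\label{symmetries}
Every $\C$-linear derivation $\partial$ of $K^{alg}$ which commutes with $\delta$ belongs to $\C\delta$.
\end{Prop}

\begin{proof}
The derivation $\partial$ defines a $K^{alg}$-point of $TY_\C$ above the generic point of $Y_\C$. Its Zariski closure $W$ is irreducible, has dimension $\dim Y$ and dominates $Y_\C$. Write $v=\sum v_i\,\partial/\partial y_i$ in \'etale coordinates. The commutation relation gives
$$\delta(\partial y_i)=\partial(v_i)=\sum_j\frac{\partial v_i}{\partial y_j}\cdot\partial y_j .$$
This is the variational equation of $v$. So $W$ is invariant under the tangent lift of $v$, and the complexification of $d\phi_t$ maps the fibre $W_y$ to $W_{\phi_t(y)}$ for all $y\in\Sigma$ and $t\in\R$.

Let $q\in\Hyp(\Sigma)$, of period $T$, be such that $W_q$ is finite and non-empty. Then $d\phi_T$ permutes $W_q$, so every element of $W_q$ is fixed by a power of $d\phi_T$. By hyperbolicity, $W_q\subset\C v(q)$. These points $q$ are Zariski-dense in $Y$. The union of the corresponding fibres is then Zariski-dense in $W$, because its closure has dimension at least $\dim Y$.

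It follows that $\partial=c\delta$ for some $c\in K^{alg}$. Now $0=[\delta,\partial]=\delta(c)\delta$, so $c\in\C$ by Proposition \ref{integrals}.
\end{proof}

\subsection{Real rational factors}

\begin{Prop}\label{factors}
If $L$ is a differential field with $\R\subset L\subset\R(Y)$, then the transcendence degree of $L$ over $\R$ is $0$ or $\dim Y$.
\end{Prop}

Suppose that $L$ is a counterexample. We fix a geometric model of $L$ and reach a contradiction after three lemmas.

The field $L$ is finitely generated over $\R$, and $\delta_{|L}\neq0$ by Proposition \ref{integrals}. So $L=\R(Z)$ for a smooth affine variety $Z$ on which $\delta$ defines a nowhere vanishing vector field $w$. We may assume that $Z$ has a nowhere vanishing form $\eta$ of top degree. Let $\overline Z$ be a projective closure of $Z$, and let $f:Y\dashrightarrow\overline Z$ be the rational map given by $L\subset\R(Y)$.

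By Hironaka's theorem, there is a proper birational morphism $\pi:\widetilde Y\to Y$ over $\R$, with $\widetilde Y$ smooth, such that $\widetilde f=f\circ\pi$ is a morphism. By generic smoothness, we may shrink $Z$ so that $\widetilde f$ is smooth over $Z$. Choose a dense open subset $U\subset Y$ over which $\pi$ is an isomorphism and which $f$ maps into $Z$. Then $f:U\to Z$ is smooth of positive relative dimension, and $df(v)=w$.

\begin{lem}\label{descends}
Let $y,y'\in\Sigma\cap U$, $u\in T_y\Sigma$ and $u'\in T_{y'}\Sigma$ satisfy $f(y)=f(y')$ and $df(u)=df(u')$. If $\phi_t(y)$ and $\phi_t(y')$ lie in $U$, then
$$f(\phi_t(y))=f(\phi_t(y'))\quad\text{and}\quad df(d\phi_t(u))=df(d\phi_t(u')).$$
\end{lem}

\begin{proof}
For small $t$, this holds because $f$ intertwines $\phi_t$ with the local flow of $w$. For arbitrary $t$, apply Lemma \ref{continuation} to $TU\times_{TZ}TU\subset TU\times TU\subset TY\times TY$.
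\end{proof}

Let $q\in\Hyp(\Sigma)\cap U$ have period $T$, and set $z=f(q)$. By Lemma \ref{descends} with $y=y'=q$, the subspace $\ker d_qf$ is invariant under $d\phi_T$. Hence $d\phi_T$ induces a linear automorphism $B$ of $T_zZ(\R)$.

\begin{lem}\label{immersion}
There is a morphism $j:U\to T^*Z$ over $Z$ such that $\alpha_y=j(y)\circ d_yf$ for all $y\in U$. Its fibres are finite.
\end{lem}

\begin{proof}
Let $q$ be as above. As $1$ is not an eigenvalue of $d\phi_T$ on $\xi_q$, the projection of $T_q\Sigma$ onto $\R v(q)$ along $\xi_q$ is a polynomial in $d\phi_T$. It therefore preserves $\ker d_qf$. But $df(v(q))=w(z)\neq0$, so this projection vanishes on $\ker d_qf$. In other words, $\ker d_qf\subset\xi_q$.

By Zariski-density, $\alpha$ vanishes on the vector bundle $\ker df$ over all of $U$. This defines $j$. By construction, $\alpha$ is the pull-back by $j$ of the canonical $1$-form of $T^*Z$. If $dj(u)=0$, we get $\alpha(u)=0$ and $i_ud\alpha=0$, hence $u=0$. So $j$ has finite fibres.
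\end{proof}

For $z\in Z(\R)$, consider the analytic manifold $\Sigma_z=\Sigma\cap U\cap f^{-1}(z)$. The relative form $\nu=\Omega/f^*\eta$ is a volume form on $\Sigma_z$. We denote by $\mu_z=|\nu|$ the associated measure.

\begin{lem}\label{finite}
The measure $\mu_z$ is finite for every $z\in Z(\R)$.
\end{lem}

\begin{proof}
Since $\pi$ is proper, the real points of $\widetilde Y$ above $\Sigma$ form a compact open subset $\widetilde\Sigma$ of $\widetilde Y(\R)$. Since $\widetilde f$ is smooth over $Z$, the set $\widetilde\Sigma\cap\widetilde f^{-1}(z)$ is a compact manifold, and $\pi^*\Omega/\widetilde f^*\eta$ is a smooth form of top degree on it. The manifold $\Sigma_z$ is an open subset of this compact manifold, and $\nu$ is the restriction of this form.
\end{proof}

\begin{proof}[Proof of Proposition \ref{factors}]
Fix $q\in\Hyp(\Sigma)\cap U$, with $T$, $z$ and $B$ as above. Since $\ker d_qf\subset\xi_q$, we have a $B$-invariant splitting
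$$T_zZ(\R)=\R w(z)\oplus df(\xi_q),$$
and $B$ has no eigenvalue of modulus one on $df(\xi_q)$. Consider the Borel set
$$S=\{y\in\Sigma_z\mid \phi_{kT}(y)\in U\text{ for all }k\in\mathbb Z\}.$$
Let $C$ be the connected component of $q$ in $\Sigma_z$. For each $k$, the condition $\phi_{kT}(y)\notin U$ defines a closed analytic subset of $C$ which does not contain $q$, and so has measure zero. Together with Lemma \ref{finite}, this gives $0<\mu_z(S)<\infty$.

Apply Lemma \ref{descends} with $y'=q$ and $t=\pm T$. It shows that $\phi_T$ is a diffeomorphism between the open subsets $\Sigma_z\cap\phi_T^{-1}(U)$ and $\Sigma_z\cap\phi_{-T}^{-1}(U)$ of $\Sigma_z$, and that $\phi_T(S)=S$. It also shows that
\begin{equation}\label{linear}
d_{\phi_T(y)}f\circ d_y\phi_T=B\circ d_yf\qquad\text{for all }y\in S .
\end{equation}
As $\phi_T$ preserves $\Omega$, it follows that $\phi_T$ multiplies $\mu_z$ on $S$ by the constant $|\det B|^{-1}$. This constant equals $1$, because $0<\mu_z(S)<\infty$. By Poincar\'e's recurrence theorem, almost every $y\in S$ is recurrent for both $\phi_T$ and $\phi_{-T}$.

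As $\phi_T$ preserves $\alpha$, equation (\ref{linear}) also gives
$$j(y)=j(\phi_{kT}(y))\circ B^k\qquad\text{for all }y\in S,\ k\in\mathbb Z .$$
Let $y$ be recurrent in both directions. Then $j(\phi_{kT}(y))$ is bounded along some sequence $k\to+\infty$, so $j(y)$ vanishes on the subspace contracted by $B$. Using a sequence $k\to-\infty$, we see that it vanishes on the expanded subspace too. Thus $j(y)$ vanishes on $df(\xi_q)$. Moreover $j(y)(w(z))=\alpha(v)=1$. These two conditions determine the covector $j(y)$.

So almost all of $S$ lies in a single fibre of $j$, which is finite by Lemma \ref{immersion}. Since $\dim\Sigma_z>0$, we get $\mu_z(S)=0$, a contradiction.
\end{proof}

\subsection{From real factors to minimality}

Proposition \ref{factors} says nothing about complex factors, or about factors of finite covers of $Y$. We handle both by Galois descent and Proposition \ref{symmetries}.

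\begin{proof}[Proof of Theorem \ref{D}]
Let $a$ realise the generic type $p$, and identify $\R(Y)$ with $\R(a)$ and $K$ with $\C(a)$. Call a finite tuple from $K^{alg}$ \textit{minimal} if its type over $\C$ is minimal. Let $F\subset K^{alg}$ be the algebraic closure of the differential field generated by $\C$ and all minimal tuples. By Proposition \ref{integrals} and Corollary \ref{minimaltuple}, we have $F\neq\C$.

Every $\sigma\in\mathrm{Gal}(K^{alg}/\R(a))$ commutes with $\delta$ and satisfies $\sigma(\C)=\C$. By quantifier elimination it is an elementary map, so it sends minimal tuples to minimal tuples. Hence $\sigma(F)=F$. The minimal polynomial over $\R(a)$ of an element of $F$ therefore has its coefficients in the differential field $L=F\cap\R(a)$. Thus $F$ is algebraic over $L$, and $L$ has positive transcendence degree over $\R$. Proposition \ref{factors} now gives $F=K^{alg}$.

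Let $c_1,\dots,c_r$ be a maximal family of minimal tuples independent over $\C$, and set $K_i=\C\langle c_i\rangle$. Every minimal tuple depends on $(c_1,\dots,c_r)$ over $\C$, so it is algebraic over the compositum $K_1\cdots K_r$. Hence $K^{alg}=(K_1\cdots K_r)^{alg}$.

By independence, $K_1\cdots K_r$ is the fraction field of $K_1\otimes_\C\dots\otimes_\C K_r$. It has a $\C$-linear derivation $\partial$ which equals $\delta$ on $K_1$ and vanishes on $K_2,\dots,K_r$. Extend $\partial$ to $K^{alg}$. The derivation $[\delta,\partial]$ vanishes on each $K_i$, hence everywhere. By Proposition \ref{symmetries}, $\partial=c\delta$ with $c\in\C$. Since $\delta$ is non-zero on each $K_i$ by Proposition \ref{integrals}, we get $c=1$ and $r=1$.

So $a$ is interalgebraic with $c_1$ over $\C$, and $p$ is minimal. It is trivial by Proposition \ref{integrals} and Theorem \ref{hs}.
\end{proof}

\section{Hyperbolic closed geodesics and their density}

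In this section, $M$ is a compact connected manifold of dimension $n\geq2$. A \textit{basic set} of a flow is a compact, transitive, locally maximal hyperbolic set. Periodic points are dense in a basic set, and they are all hyperbolic. We refer to \cite{FH} for this fact, and for the stable manifolds, local product structure and persistence of basic sets.

\subsection{Non-positive curvature}

A unit vector has \textit{rank one} if its geodesic has no non-zero parallel normal Jacobi field. This is an open condition.

\begin{Thm}\label{rank}
Assume that $M$ has non-positive curvature.
\begin{itemize}
\item[(i)] \textup{(Ballmann, \cite{Ba1})} If $M$ has rank one, the periodic vectors are dense in $SM$.
\item[(ii)] \textup{(Ballmann, \cite{Ba2}; Burns--Spatzier, \cite{BS})} Otherwise, the universal cover of $M$ is a non-trivial Riemannian product or an irreducible symmetric space of rank $\geq2$.
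\end{itemize}
\end{Thm}

\begin{cor}\label{opendense}
Assume that the geodesic flow of $M$ is Anosov, or that $M$ has non-positive curvature and rank one. Then $\Hyp(SM)$ is dense in a non-empty open subset of $SM$.
\end{cor}

\begin{proof}
The periodic orbits of a volume-preserving Anosov flow are hyperbolic and dense \cite{An}. In the second case, by Theorem \ref{rank}(i), it suffices to see that a periodic vector of rank one is hyperbolic. An eigenvalue of modulus one would give a non-zero normal Jacobi field $J$ which is bounded on $\R$. In non-positive curvature, $(|J|^2)''\geq2|J'|^2$. A bounded convex function on $\R$ is constant, so $J$ would be parallel.
\end{proof}

\subsection{Thick sets}

The next definition is modelled on Moser's argument \cite{Mo} that a horseshoe prevents the existence of analytic integrals.

\begin{defn}
A non-empty subset $\Lambda$ of a manifold is \textit{thick} if, for every $x\in\Lambda$, every $\mathcal C^2$ function $P$ which is defined near $x$ and vanishes on $\Lambda$ satisfies $d_xP=0$.
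\end{defn}

\begin{lem}\label{thickdense}
Let $Y$ be a smooth irreducible variety over $\R$. Every thick subset $\Lambda$ of $Y(\R)$, and in particular every non-empty open subset, is Zariski-dense in $Y$.
\end{lem}

\begin{proof}
The set $\Lambda$ contains a smooth point $x$ of its Zariski closure $W$. If $W\neq Y$, some local equation of $W$ has a non-zero differential at $x$.
\end{proof}

\begin{Thm}\label{katok}
Let $M$ be a compact Riemannian surface.
\begin{itemize}
\item[(i)] \textup{(Dinaburg, \cite{Di})} If $\chi(M)<0$, the geodesic flow has positive topological entropy.
\item[(ii)] \textup{(Katok, \cite{Ka}; for flows see \cite{LY}, \cite{LS})} If the geodesic flow has positive topological entropy, it has a horseshoe, that is, a basic set on which it is a suspension of a full shift on at least two symbols.
\end{itemize}
\end{Thm}

\begin{lem}\label{horseshoe}
A horseshoe $\Lambda$ of a flow on a $3$-manifold is thick.
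\end{lem}

\begin{proof}
Every $x\in\Lambda$ is a limit of points of $\Lambda\setminus\{x\}$ along each of three $\mathcal C^1$ curves: its orbit, its local strong stable manifold and its local strong unstable manifold. The tangent lines of these curves span the tangent space at $x$.
\end{proof}

\subsection{Thick basic sets in higher dimension}

In higher dimension, a horseshoe may lie in a proper submanifold. We construct basic sets which remain thick under perturbation. The second step below is the non-stationary linearisation of a pinched contraction (compare \cite{GK}).

\begin{Prop}\label{robust}
The manifold $M$ carries a non-empty $\mathcal C^\infty$-open set $\mathcal N$ of Riemannian metrics whose geodesic flows have a thick basic set.
\end{Prop}

\begin{proof}
\textit{Step 1: a model metric.} Choose a classical Schottky group $\Gamma$ of orientation-preserving isometries of $\mathbb H^n$ whose limit set $\mathcal L\subset\mathbb S^{n-1}$ lies in no round hypersphere. For $n\geq3$, take high powers of loxodromic elements with distinct fixed points, $n+1$ of which are affinely independent. For $n=2$, take the group of a pair of pants.

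No non-empty open subset $O$ of $\mathcal L$ lies in a hypersphere. Indeed, choose $\gamma\in\Gamma$ with its repelling fixed point in $O$. As $\mathcal L$ is perfect, it contains $n+1$ affinely independent points distinct from the attracting fixed point of $\gamma$. These points all belong to $\gamma^k(O)$ for large $k$.

The quotient $\mathbb H^n/\Gamma$ is the interior of a boundary connected sum of copies of $\mathbb S^1\times\mathbb D^{n-1}$, so it embeds in a chart of $M$. Choose a metric $g_0$ on $M$ which is the hyperbolic metric on a large compact neighbourhood of the convex core. The unit vectors whose geodesics stay in the convex core form a basic set $\Lambda_0$.

Let $x\in\Lambda_0$. In the unit tangent bundle of $\mathbb H^n$, the strong unstable manifold of a lift of $x$ is a horosphere, with a flat parametrisation $\iota_x$ by $E^u_x$. The forward endpoint map sends affine hyperplanes of this horosphere into hyperspheres. It sends the points of $\Lambda_0$ near $x$ onto an open subset of $\mathcal L$. Therefore:
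\begin{equation}\label{span}
\text{for every }\epsilon>0,\text{ the vectors }e\in E^u_x\text{ with }|e|<\epsilon\text{ and }\iota_x(e)\in\Lambda_0\text{ span }E^u_x .
\end{equation}

\textit{Step 2: linearisation.} Identify the unit tangent bundles of all metrics by radial projection. Fix an auxiliary metric on this manifold, with distance $d$ and exponential map $\Exp$. For $g$ in a neighbourhood $\mathcal N$ of $g_0$, the geodesic flow $(\phi_t)$ of $g$ has a basic set $\Lambda_g$ which depends continuously on $g$. For a small fixed $r>0$, the spaces $E^u_x$ and the local strong unstable manifolds $W^u_r(x)$ depend continuously on $(g,x)$.

For $g_0$, the exponential rates of expansion and contraction are all equal to $1$. Set $a=0.9$ and $b=1.1$, so that $b<2a$. After shrinking $\mathcal N$ and $r$, there is a constant $C$ such that
$$\|d_x\phi_k\|\leq Ce^{bk},\qquad d(\phi_{-k}(x),\phi_{-k}(y))\leq Ce^{-ak}d(x,y)$$
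for all $g\in\mathcal N$, $x\in\Lambda_g$, $y\in W^u_r(x)$ and $k\in\mathbb N$. Define
$$\psi^k_x(y)=d\phi_k\big(\Exp^{-1}_{\phi_{-k}(x)}(\phi_{-k}(y))\big).$$
Taylor's formula for $\phi_1$ gives $\psi_x^{k+1}(y)-\psi^k_x(y)=O(e^{(b-2a)k}d(x,y)^2)$, uniformly. So $\psi^k_x(y)$ converges to a vector $\psi_x(y)$ which is continuous in $(g,x,y)$ and satisfies
\begin{equation}\label{psi}
\psi_x(y)=\Exp_x^{-1}(y)+O(d(x,y)^2),\qquad \psi_{\phi_{-k}(x)}(\phi_{-k}(y))=d\phi_{-k}(\psi_x(y)).
\end{equation}
By (\ref{psi}), the backward iterates of $\psi_x(y)$ tend to $0$, so $\psi_x(y)\in E^u_x$. For $g=g_0$, the flow is linear in the parametrisations $\iota_x$, and hence $\psi_x=\iota_x^{-1}$.

\textit{Step 3: a uniform bound.} We claim that, after shrinking $\mathcal N$, there is $\beta>0$ with the following property. For all $g\in\mathcal N$, $x\in\Lambda_g$ and every linear form $\ell$ on $E^u_x$,
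\begin{equation}\label{uniform}
|\ell(\psi_x(y))|\geq\beta\|\ell\|\quad\text{for some }y\in\Lambda_g\cap W^u_r(x).
\end{equation}
Otherwise, there are $g_i\to g_0$, points $x_i\in\Lambda_{g_i}$ and forms $\ell_i$ of norm one such that $\ell_i\circ\psi_{x_i}$ tends uniformly to $0$ on $\Lambda_{g_i}\cap W^u_r(x_i)$. We may assume that $x_i\to x\in\Lambda_0$ and $\ell_i\to\ell$. By (\ref{span}), there is $y\in\Lambda_0\cap W^u_{r/2}(x)$, as close to $x$ as we wish, with $\ell(\psi_x(y))\neq0$.

Approximate $y$ by points of $\Lambda_{g_i}$, and project these points to $W^u_r(x_i)$ along their local weak stable manifolds. By the local product structure, we get points $y_i\in\Lambda_{g_i}\cap W^u_r(x_i)$ with $y_i\to y$. Then $\ell_i(\psi_{x_i}(y_i))\to\ell(\psi_x(y))\neq0$, a contradiction.

\textit{Step 4: thickness.} Let $g\in\mathcal N$ and $x\in\Lambda_g$. Let $P$ be a $\mathcal C^2$ function vanishing on $\Lambda_g$ near $x$, and let $\ell$ be the restriction of $d_xP$ to $E^u_x$. The form $\ell_k=\ell\circ d\phi_{-k}$ on $E^u_{\phi_k(x)}$ satisfies $\|\ell\|\leq Ce^{bk}\|\ell_k\|$. Let $y_k$ be given by (\ref{uniform}) for $\ell_k$. The point $\phi_{-k}(y_k)\in\Lambda_g$ is at distance $O(e^{-ak})$ from $x$. For large $k$, Taylor's formula and (\ref{psi}) give
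$$0=P(\phi_{-k}(y_k))=\ell_k(\psi_{\phi_k(x)}(y_k))+O(e^{-2ak}).$$
Hence $\|\ell_k\|=O(e^{-2ak})$ and $\|\ell\|=O(e^{(b-2a)k})$. Letting $k\to\infty$, we get $\ell=0$.

So $d_xP$ vanishes on $E^u_x$. After shrinking $\mathcal N$ once more, the same argument for the reversed flow shows that it vanishes on $E^s_x$. It vanishes in the direction of the flow because $\Lambda_g$ is invariant. Hence $d_xP=0$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Minimality of the geodesic equation}

\begin{Thm}\label{main}
Let $(X,g)$ be an absolutely irreducible smooth pseudo-Riemannian variety over $\R$ of dimension $n\geq2$, with a Riemannian component $M$. Assume that $\Hyp(SM)$ is Zariski-dense in $SX$. This is the case if the geodesic flow of $M$ has a thick basic set.

Then, for every $c\in\C\setminus\{0\}$, the $D$-variety $(H_g^{-1}(c),v)$ is absolutely irreducible and its generic type is minimal and trivial.
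\end{Thm}

\begin{proof}
A basic set lies in the closure of $\Hyp(SM)$, so the assertion about thick sets follows from Lemma \ref{thickdense}. By Lemma \ref{reeb}(i), $(SX,v)$ is an absolutely irreducible Reeb $D$-variety of dimension $2n-1\geq3$, and $SM$ is a compact connected component of $SX(\R)$. We apply Theorem \ref{D} and then Lemma \ref{reeb}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In negative curvature, the geodesic flow is Anosov \cite{An}. In cases (a) and (b), the set $\Hyp(SM)$ is Zariski-dense by Corollary \ref{opendense} and Lemma \ref{thickdense}. In case (c), there is a thick basic set by Theorem \ref{katok} and Lemma \ref{horseshoe}. So Theorem \ref{main} applies in each case.
\end{proof}

For algebraic metrics, case (c) strengthens the absence of rational integrals which follows from Kozlov's theorem \cite{Ko} on surfaces of genus $\geq 2$. The next corollary translates Theorem \ref{A} in terms of geodesics. Its first part extends the corollary obtained in \cite{J3} for negatively curved surfaces.

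\begin{cor}
Under the hypotheses of Theorem \ref{A}, let $\gamma_1,\dots,\gamma_r:\R\to SM$ be orbits of the geodesic flow, each of them Zariski-dense in $SX$.
\begin{itemize}
\item[(i)] Write $i\sim j$ if the curve $t\mapsto(\gamma_i(t),\gamma_j(t))$ is not Zariski-dense in $(SX)^2$. This is an equivalence relation. If it has $s$ classes, the Zariski closure of the curve $(\gamma_1,\dots,\gamma_r)$ has dimension $s(2n-1)$.
\item[(ii)] Let $\C=F_0\subset\dots\subset F_l$ be differential fields of germs of meromorphic functions at $0$. Assume that each $F_{i+1}$ either has transcendence degree less than $2n-1$ over $F_i$, or is generated over $F_i$ by solutions of a linear differential equation over $F_i$. Then $F_l(\gamma_1)$ has transcendence degree $2n-1$ over $F_l$.
\end{itemize}
\end{cor}

\begin{proof}
Embed the field of germs in $\mathcal U$ over $\C$. Each $\gamma_i$ then realises the generic type. By minimality, $i\sim j$ means that $\gamma_i$ and $\gamma_j$ are interalgebraic over $\C$. By triviality, representatives of the classes are independent. This proves (i).

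If $\gamma_1$ were generic over $F_i$ but not over $F_{i+1}$, it would be algebraic over $F_{i+1}$. For an extension of the first kind, this is excluded by the transcendence degree. For one of the second kind, it is excluded by orthogonality to the constants, since the solution set of a linear equation is internal to the constants.
\end{proof}

\subsection{The converse in non-positive curvature}

\begin{proof}[Proof of Theorem \ref{B}]
The implication (i)$\Rightarrow$(ii) is Theorem \ref{A}(b), and (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) hold in general. Assume that $M$ does not have rank one. We construct a non-constant rational integral.

Let $\mathfrak h_x\subset\mathfrak{so}(T_xM)\simeq\Lambda^2T_xM$ be the holonomy algebra at $x\in M$. We claim that $\dim(\mathfrak h_xu)$ is not the same for all non-zero $u\in T_xM$. By Theorem \ref{rank}(ii), there are two cases.
\begin{itemize}
\item If the universal cover is a product, then $\mathfrak h_x(u_1+u_2)=\mathfrak h_xu_1\oplus\mathfrak h_xu_2$ for $u_1$ and $u_2$ tangent to the two factors. A common dimension $e$ would satisfy $e=2e$. Then $\mathfrak h_x=0$ and $M$ would be flat.
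\item If it is an irreducible symmetric space of rank $\geq2$, then $\mathfrak h_x$ is the isotropy algebra. The orbit of a non-zero singular vector has smaller dimension than the orbit of a regular vector.
\end{itemize}

Let $\Pi_x$ be the orthogonal projection of $\Lambda^2T_xM$ onto $\mathfrak h_x$. For a unit vector $u\in T_xM$, consider the symmetric form
$$Q_u(e,e')=\langle\Pi_x(u\wedge e),\Pi_x(u\wedge e')\rangle$$
on $T_xM$. Its kernel is $(\mathfrak h_xu)^\perp$, so its rank is $\dim(\mathfrak h_xu)$. By the claim, some coefficient $h(u)$ of the characteristic polynomial of $Q_u$ with respect to $g$ is a non-constant smooth function on $SM$. The tensor $\Pi$ is parallel, so $h$ is invariant under the geodesic flow.

It remains to see that $h$ is rational. As $g$ is analytic, $\mathfrak h_x$ is spanned by the values at $x$ of the curvature tensor $R$ and of its covariant derivatives \cite[II.10.8 and III.9.2]{KN}. The tensors $\nabla^kR$ are algebraic. Their values on algebraic vector fields generate a coherent subsheaf of the sheaf of sections of $\Lambda^2TX$. On a dense open subset $X'\subset X$, this subsheaf is a subbundle, whose fibre at $x\in M\cap X'$ is $\mathfrak h_x$. The metric is positive definite on these fibres, so after shrinking $X'$ it is non-degenerate on the subbundle.

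Thus $\Pi$ is given by a regular tensor on $X'$, and $h$ agrees with a rational function on a dense open subset of $SM$. This rational function is not constant, and it is an integral of $v$ by Lemma \ref{thickdense}.
\end{proof}

\subsection{Very general metrics}

We use a standard principle, which also appears in \cite{J4}. If $k\subset\C$ is a countable field, two tuples of the same length which are algebraically independent over $k$ are conjugate under $\mathrm{Aut}(\C/k)$. Every automorphism of $\C$ extends to $\mathcal U$. So, in a family of $D$-varieties defined over $k$ and parametrised by an affine space, \textit{if one generic member has a minimal and trivial generic type, then all generic members do}. Note also that every non-empty open set of real parameters contains a point which is generic over $k$.

\begin{proof}[Proof of Theorem \ref{C}]
Let $M$ be a compact connected component of $X(\R)$, and let $\mathcal N$ be given by Proposition \ref{robust}. Extend a metric from $\mathcal N$ to a smooth symmetric $2$-form on $\R^N$, and approximate its coefficients by polynomials in the $\mathcal C^\infty$-topology. We obtain $d_0$ such that, for $d\geq d_0$, the open set $\{g\in V_d(\R)\mid g_{|M}\in\mathcal N\}$ is non-empty.

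Choose $g$ in this set, generic over $k$. The form $g$ is non-degenerate on a Zariski-open subset of $X$ containing $M$. Then $M$ is a Riemannian component whose geodesic flow has a thick basic set. Theorem \ref{main} gives the conclusion for $g$, hence for all generic elements of $V_d(\C)$.
\end{proof}

This refines the first approximation theorem of \cite{J2}.

\begin{cor}\label{approx}
Let $M$ be a compact connected smooth manifold of dimension $\geq2$, and let $\mathcal V$ be a non-empty $\mathcal C^\infty$-open set of Riemannian metrics on $M$. There exist an absolutely irreducible smooth pseudo-Riemannian variety $(X,g)$ over $\R$ and a diffeomorphism $\varphi:M\to X(\R)$ such that $\varphi^*g\in\mathcal V$ and the generic type of $(SX,v)$ is minimal and trivial.
\end{cor}

\begin{proof}
By Tognoli's theorem \cite[Theorem 14.1.10]{BCR}, we may assume that $M=X(\R)$ for a smooth locally closed subvariety $X\subset\A^N_\R$. Replace $X$ by its connected component containing $M$, which is absolutely irreducible because it is smooth and has a real point. For large $d$, the set $\{g\in V_d(\R)\mid g_{|M}\in\mathcal V\}$ is open and non-empty. Apply Theorem \ref{C} to a generic element of this set.
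\end{proof}

\begin{cor}\label{quartic}
Let $P\in\C[x_1,x_2,x_3]$ be a polynomial of degree $d\geq4$ whose $\binom{d+3}{3}$ coefficients are algebraically independent over $\mathbb Q$. The unitary geodesic $D$-variety of the surface $\{P=0\}$, for the metric $dx_1^2+dx_2^2+dx_3^2$, has a minimal and trivial generic type.
\end{cor}

\begin{proof}
The function $P_0=\sum_{i=1}^3(x_i^2-1)^2-\frac32$ is a proper Morse function on $\R^3$, and $0$ is a regular value. Below this level, it has $8$ critical points of index $0$ and $12$ of index $1$. So $\{P_0\leq0\}$ has Euler characteristic $-4$, and its boundary has Euler characteristic $-8$.

Hence the real zero set of every real polynomial of degree $\leq d$ close to $P_0$ has a compact component with negative Euler characteristic. Choose such a polynomial which is generic over $\mathbb Q$. It defines a smooth absolutely irreducible surface, to which Theorem \ref{A}(c) applies. The conclusion follows for every generic $P$.
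\end{proof}

By Jacobi's theorem, the geodesic equation of a quadric has a non-constant rational integral, so Corollary \ref{quartic} fails for $d=2$. We do not settle the case $d=3$.

\begin{thebibliography}{BCR}

\bibitem[An]{An} D. V. Anosov, \textit{Geodesic flows on closed Riemannian manifolds of negative curvature}, Trudy Mat. Inst. Steklov. 90 (1967).

\bibitem[Ba1]{Ba1} W. Ballmann, \textit{Axial isometries of manifolds of non-positive curvature}, Math. Ann. 259 (1982).

\bibitem[Ba2]{Ba2} W. Ballmann, \textit{Nonpositively curved manifolds of higher rank}, Ann. of Math. 122 (1985).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \textit{Real algebraic geometry}, Springer, 1998.

\bibitem[BS]{BS} K. Burns and R. Spatzier, \textit{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES 65 (1987).

\bibitem[CFN]{CFN} G. Casale, J. Freitag and J. Nagloo, \textit{Ax--Lindemann--Weierstrass with derivatives and the genus $0$ Fuchsian groups}, Ann. of Math. 192 (2020).

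\bibitem[Di]{Di} E. I. Dinaburg, \textit{On the relations among various entropy characteristics of dynamical systems}, Math. USSR Izv. 5 (1971).

\bibitem[FH]{FH} T. Fisher and B. Hasselblatt, \textit{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem[GK]{GK} M. Guysinsky and A. Katok, \textit{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. 5 (1998).

\bibitem[HI]{HI} E. Hrushovski and M. Itai, \textit{On model complete differential fields}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[J1]{J1} R. Jaoui, \textit{Corps diff\'erentiels et flots g\'eod\'esiques I}, Bull. Soc. Math. France 148 (2020).

\bibitem[J2]{J2} R. Jaoui, \textit{Differential fields and geodesic flows II: geodesic flows of pseudo-Riemannian algebraic varieties}, arXiv:1703.02890.

\bibitem[J3]{J3} R. Jaoui, \textit{Rational factors, invariant foliations and algebraic disintegration of compact mixing Anosov flows of dimension $3$}, Confluentes Math. 12 (2020), no. 2, 49--78.

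\bibitem[J4]{J4} R. Jaoui, \textit{On the density of strongly minimal algebraic vector fields}, arXiv:2301.06362.

\bibitem[JM]{JM} R. Jaoui and R. Moosa, \textit{Abelian reduction in differential-algebraic and bimeromorphic geometry}, Ann. Inst. Fourier.

\bibitem[Ka]{Ka} A. Katok, \textit{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[KN]{KN} S. Kobayashi and K. Nomizu, \textit{Foundations of differential geometry}, Vol. I, Interscience, 1963.

\bibitem[Ko]{Ko} V. V. Kozlov, \textit{Topological obstructions to the integrability of natural mechanical systems}, Soviet Math. Dokl. 20 (1979).

\bibitem[LS]{LS} Y. Lima and O. Sarig, \textit{Symbolic dynamics for three-dimensional flows with positive topological entropy}, J. Eur. Math. Soc. 21 (2019), 199--256.

\bibitem[LY]{LY} Z. Lian and L.-S. Young, \textit{Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces}, J. Amer. Math. Soc. 25 (2012).

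\bibitem[Mo]{Mo} J. Moser, \textit{Stable and random motions in dynamical systems}, Princeton University Press, 1973.

\bibitem[MP]{MP} R. Moosa and A. Pillay, \textit{Some model theory of fibrations and algebraic reductions}, Selecta Math. 20 (2014).

\end{thebibliography}

\end{document}
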